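\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\renewcommand{\qedsymbol}{Q.E.D.}

\begin{document}
\title{Generic surface diffeomorphisms with no smoother topological model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a closed surface and let $r\ge2$ be an integer or $\infty$. Write $\D^r$ either for the group $\Diff^r(M)$ with the $C^r$ topology or for its subspace of maps preserving a given smooth area form. We treat the two cases together. A diffeomorphism $g$ is a \emph{model} of $f$ if
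\begin{equation}\label{conj}
h\circ f=g\circ h
\end{equation}
for some homeomorphism $h$ of $M$. Models are never required to preserve area. A property is \emph{generic} in an open subset of $\D^r$ if it holds on a countable intersection of open dense subsets.

In 1975 Harrison \cite{H1} proved that \emph{for each finite $r$, every surface carries a $C^r$ diffeomorphism with no model of class $C^{r+1}$}; see \cite{H2} for real exponents and higher dimensions. Her surface examples contain infinitely many circles of fixed points, so they are very far from generic. At the other extreme, a structurally stable map is conjugate to all its neighbours, and hence has a real analytic model. This leaves the generic form of the smoothing problem:

\medskip
\emph{Does a generic $C^r$ diffeomorphism have a model of class $C^{r+1}$? Does a generic $C^\infty$ diffeomorphism have a real analytic model?}
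\medskip

Two results point towards a negative answer. Both concern open sets in which homoclinic tangencies are dense.

In 1999 Kaloshin \cite{Kal} showed that for a generic map in such a set the number of periodic points grows arbitrarily fast along a subsequence. By the bound of Artin and Mazur \cite{AM}, such a map has no real algebraic (Nash) model. Fast growth alone does not exclude analytic models, since Asaoka \cite{As} has found analytic maps with arbitrarily fast growth.

In 2005 Downarowicz and Newhouse \cite{DN} showed that, for finite $r$, generic maps in such sets have positive tail entropy. The tail entropy of a $C^\infty$ map vanishes \cite{Y,Bu}, so these maps have no $C^\infty$ model. This argument does not exclude any finite smoothness $s$. Indeed, the Yomdin--Buzzi bound for a $C^s$ model $g$ is proportional to $s^{-1}\log\|Dg\|$, and $\|Dg\|$ is not a topological invariant. The argument also says nothing when $r=\infty$.

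As far as we know, both questions have remained open. We answer them with no loss of smoothness.

A \emph{saddle} is a periodic point with one multiplier inside and one outside the unit circle. Two saddles are \emph{related} if the unstable manifold of the orbit of each one meets the stable manifold of the orbit of the other transversally. This is an equivalence relation, and it survives small perturbations.

\begin{Def}
A \emph{Newhouse domain} is a nonempty open set $\N\subset\D^r$ together with a saddle $p_f$, depending continuously on $f\in\N$, whose orbit has a transverse homoclinic point for every $f\in\N$ and a homoclinic tangency for a dense set of $f\in\N$.
\end{Def}

Every neighbourhood of a map with a homoclinic tangency contains a Newhouse domain. This is due to Newhouse \cite{N1}, and to Duarte \cite{Du} in the area-preserving case. Our first result is the following.

\begin{Thm}\label{smooth}
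Let $\N\subset\D^r$ be a Newhouse domain.

\textup{(a)} If $r<\infty$, then a generic $f\in\N$ has no model of class $C^s$ for any real $s>r$.

\textup{(b)} If $r=\infty$, then a generic $f\in\N$ has no real analytic model, and no model of any Gevrey class.
\end{Thm}

Thus the number $r$ can be read off from the topological dynamics of a generic map in $\N$. The word ``generic'' cannot be improved to ``open and dense'' in (a), because $C^\infty$ maps are dense. Theorem \ref{smooth} is a special case of the main result.

\begin{Thm}\label{main}
Let $\N\subset\D^r$ be a Newhouse domain, $2\le r\le\infty$, and let $\K$ be any countable union of compact subsets of $\Diff^r(M)$. Then a generic $f\in\N$ has no model in $\K$.
\end{Thm}

\begin{Cor}\label{fam}
No countable collection of continuous finite-parameter families in $\Diff^r(M)$ contains models for a non-meager subset of $\N$.
\end{Cor}

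\begin{Cor}\label{ell}
Theorems \ref{smooth} and \ref{main} hold with $\N$ replaced by any open set in which maps with a homoclinic tangency are dense. In particular, a generic $C^\infty$ area-preserving map with an elliptic periodic point is not topologically conjugate to a real analytic map.
\end{Cor}

The main difficulty is that a model might make room for extra derivatives by expanding faster than $f$ does. We show that it cannot. Recall that the unstable manifold of a saddle of a $C^{1+\alpha}$ diffeomorphism has a \emph{linearizing parameter}: a $C^1$ parameter $t\in\R$, unique up to a constant factor, in which the return map is linear. The same holds for the stable manifold.

\begin{Thm}\label{rigid}
Every Newhouse domain $\N\subset\D^r$ contains a residual set $\mathcal R$ with the following property. Let $f\in\mathcal R$, let $g$ be any $C^{1+\alpha}$ diffeomorphism, $\alpha>0$, and let $h$ be a homeomorphism satisfying \eqref{conj}. Then for every saddle $q$ related to $p_f$:

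\textup{(a)} $h(q)$ is a saddle of $g$ with the same multipliers as $q$;

\textup{(b)} the restrictions of $h$ to $W^u(q)$ and to $W^s(q)$ are linear in the linearizing parameters.
\end{Thm}

No hyperbolicity, transversality or genericity is assumed for $g$.

\subsection{Tangencies and moduli}
Palis \cite{P} discovered that if $W^u(q)$ and $W^s(p)$ have a one-sided tangency, then the ratio of the logarithms of the unstable multiplier of $p$ and the stable multiplier of $q$ is a topological invariant. De Melo \cite{dM} studied the resulting rigidity of conjugacies along invariant manifolds, and Posthumus \cite{Po} found further invariants in the homoclinic case. Gonchenko, Shilnikov and Turaev \cite{GST} showed that maps with infinitely many such moduli are dense in Newhouse domains.

These results require an exact tangency between invariant manifolds of periodic points. By the Kupka--Smale theorem, a generic map has none. We use Palis's comparison of scales, but along a sequence of near-tangencies with unbounded transition times. The corresponding contacts for $g$ may be arbitrarily degenerate, and we deal with this by a concavity argument (Section \ref{second}).

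The Baire argument follows the method of \cite{Kal}: a flat degeneracy is dense, it can be unfolded so as to violate any prescribed bound on an open set, and these open sets are then intersected. The unfolding of a flat tangency into a cosine wave is the one used in \cite{DN}.

Section \ref{sec2} contains the proof of Theorem \ref{rigid}. Theorems \ref{main} and \ref{smooth} and the corollaries are derived in Section \ref{sec3}. Section \ref{sec4} lists some questions that we do not settle.

\section{Near-tangencies in a Newhouse domain and rigidity of conjugacies}\label{sec2}

Besides standard facts about invariant manifolds and horseshoes \cite{PM,PT}, we use three known theorems.

\begin{Thm}[Gonchenko--Shilnikov--Turaev \cite{GST,GTS}; see also \cite{Kal}]\label{gst}
Suppose that the orbit of a saddle of $f\in\D^r$ has a homoclinic tangency, and let $k$ be a positive integer. Then arbitrarily close to $f$ in $\D^r$ there is a $C^\infty$ map for which the continuation of this orbit has a homoclinic tangency of order at least $k$. That is, in local coordinates the two curves differ by $O(\xi^{k+1})$.
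\end{Thm}

\begin{Thm}[\cite{ZZ,N2}]\label{lin}
A $C^{1+\alpha}$ surface diffeomorphism is linear in some $C^{1+\beta}$ chart, $\beta>0$, around any saddle fixed point.
\end{Thm}

\begin{Thm}[Katok \cite{Kat}; {\cite[Theorem S.5.9]{KM}}]\label{katok}
Suppose that a $C^{1+\alpha}$ diffeomorphism of $M$ has an ergodic invariant probability measure of positive entropy. Then every neighbourhood of the support of this measure contains a horseshoe, that is, an infinite, transitive, locally maximal hyperbolic set.
\end{Thm}

\subsection{A scheme of the proof of Theorem \ref{rigid}}
There are four steps.

\emph{The first step.} For a generic $f$, the invariant manifolds of any two saddles related to $p_f$ come extremely close to a one-sided tangency, infinitely often.

\emph{The second step.} If $h$ sends two such saddles to saddles of $g$, then $h$ is a power function along their invariant manifolds.

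\emph{The third step.} By Theorem \ref{katok}, $g$ has a horseshoe inside the image of a horseshoe of $f$. At its periodic points the power is equal to one.

\emph{The fourth step.} Linearity spreads from this horseshoe to all saddles related to $p_f$.

\subsection{The first step: boxes with a prescribed gap}\label{first}
Fix a Riemannian metric and a finite atlas of smooth charts, each of which extends to a neighbourhood of the closure of its domain. In the area-preserving case take area-preserving charts. An \emph{admissible chart} is one of these charts composed with a rigid motion of the plane. Let $W^u_\delta(q)$ and $W^s_\delta(q)$ be the open arcs of length $2\delta$ centred at $q$ in $W^u(q)$ and $W^s(q)$.

\begin{Def}
Let $p,q$ be saddles of $f$, possibly equal, and let $j\ge1$. A \emph{$j$-box from $q$ to $p$} consists of a square $\Pi=\{|\xi|,|\eta|\le\rho\}$ in an admissible chart, positive integers $m,n$, and $C^1$ functions $\varphi,\psi:[-\rho,\rho]\to(-\rho/2,\rho/2)$ with $|\varphi'|,|\psi'|<1$, such that, with $T=m+n$:
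\begin{itemize}
\item[(B1)] $\rho<e^{-jT}$;
\item[(B2)] $f^{-m}(\Pi)$ and $f^n(\Pi)$ lie in the open balls of radius $1/j$ about $q$ and $p$ respectively;
\item[(B3)] $f^{-m}(\operatorname{graph}\varphi)\subset W^u_{1/j}(q)$ and $f^{n}(\operatorname{graph}\psi)\subset W^s_{1/j}(p)$.
\end{itemize}
The \emph{gap} of the box is the function $\Delta=\varphi-\psi$.
\end{Def}

Compact arcs of invariant manifolds vary continuously in the $C^1$ topology. Hence boxes persist: every map close to $f$ has a $j$-box with the same $\Pi,m,n$ and with a uniformly close gap.

\begin{Prop}\label{flex}
Let $\U\subset\N$ be a nonempty open set on which saddles $p,q$ are defined, vary continuously and are related to $p_f$. Let $j\ge1$. Then there are an integer $k$ with $1\le k\le r$, a number $\eps>0$, a square $\Pi$ and times $m,n$ with the following property. Every $\theta\in C^\infty[-\rho,\rho]$ with $\|\theta\|_{C^k}<\eps$ is the gap of a $j$-box from $q$ to $p$, with square $\Pi$ and times $m,n$, of some $f\in\U$.
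\end{Prop}

\begin{proof}
Choose a finite $k\le r$ such that $\U$ contains a nonempty subset $\mathcal V$ of $\D^r$ that is open in the $C^k$ topology. By Theorem \ref{gst}, there is a $C^\infty$ map $f_1\in\mathcal V$ for which the orbit of $p_{f_1}$ has a homoclinic tangency of order at least $k$ at a point $z$. Take an admissible chart centred at $z$ in which the common tangent is horizontal. The unstable and stable arcs through $z$ are then graphs of functions $\varphi_0$ and $\psi_0$, with $\varphi_0-\psi_0=O(\xi^{k+1})$.

By the $C^k$ inclination lemma, on an interval $|\xi|\le\delta$ there are sequences $\varphi_i\to\varphi_0$ and $\psi_i\to\psi_0$, converging in $C^k$, such that $\operatorname{graph}\varphi_i$ lies in the unstable manifold of the orbit of $q$ and $\operatorname{graph}\psi_i$ lies in the stable manifold of the orbit of $p$. We take $\delta$ so small, and $i$ so large, that all slopes are less than $1/4$.

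The negative iterates of $\operatorname{graph}\varphi_i$ first follow the negative iterates of $z$. They then follow a fixed transverse orbit that goes from the orbit of $q$ to the orbit of $p_{f_1}$. The closure of these two sets of points does not contain $z$. A similar statement holds for the positive iterates of $\operatorname{graph}\psi_i$. Hence, if $\delta$ is small, the square $V=\{|\xi|,|\eta|\le2\delta\}$ misses all these iterates for all large $i$. It also misses small local invariant manifolds of the orbits of $p$ and $q$.

Fix a smooth function $\zeta$ supported in the interior of $V$ and equal to $1$ on $\{|\xi|,|\eta|\le\delta\}$. For a smooth function $\chi$ supported in $(-\delta,\delta)$, let $E_\chi$ be the time-one map of the Hamiltonian $\zeta\cdot\int_0^\xi\chi$. With the appropriate sign convention, and for small $\chi$,
\[
E_\chi(\xi,\eta)=(\xi,\eta+\chi(\xi))\qquad\text{for }|\xi|\le\delta,\ |\eta|\le\delta/2 .
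\]
There is $\eps_0>0$ such that this formula holds, and $f_\chi=E_\chi\circ f_1$ lies in $\mathcal V$, whenever $\|\chi\|_{C^k}<\eps_0$. By the choice of $V$, the graph of $\psi_i$ is still a stable arc of $f_\chi$, with unchanged positive iterates. The graph of $\varphi_i+\chi$ is an unstable arc of $f_\chi$, and its negative iterates are those of $\operatorname{graph}\varphi_i$ under $f_1$.

Let $\kappa$ be a smooth function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. The $C^k$ norm of $\kappa(\xi/\delta_1)(\psi_0-\varphi_0)$ is $O(\delta_1)$. So we can fix a small $\delta_1$, and then a large $i$, such that $\chi_0=\kappa(\xi/\delta_1)(\psi_i-\varphi_i)$ has $C^k$ norm less than $\eps_0/2$. For $f_{\chi_0}$ the two arcs coincide over $|\xi|\le\delta_1$.

Move the centre of the chart to $z_1=(0,\psi_i(0))$. Choose $m,n$ such that $f_{\chi_0}^{-m}(z_1)\in W^u_{1/j}(q)$ and $f_{\chi_0}^{n}(z_1)\in W^s_{1/j}(p)$, taking them so large that these points lie in the local manifolds that miss $V$. Then choose $\rho<\delta_1$ small. This gives a $j$-box of $f_{\chi_0}$ with zero gap.

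Finally, extend $\theta$ to a smooth function $\tilde\theta$ supported in $(-\delta,\delta)$ with $\|\tilde\theta\|_{C^k}\le C\|\theta\|_{C^k}$, where $C$ does not depend on $\theta$. If $\eps$ is small, the map $f_{\chi_0+\tilde\theta}$ has the required box.
\end{proof}

\begin{Def}
A \emph{$j$-fold} is a $j$-box together with a number $\sigma>0$ such that
\begin{equation}\label{fold}
\sigma^{1/j}<\min\{\rho,\ \Delta(-\rho),\ \Delta(\rho)\},\qquad |\min\Delta|<\sigma^2 .
\end{equation}
\end{Def}

\begin{Prop}\label{gen}
There is a residual set $\mathcal R\subset\N$ such that, for $f\in\mathcal R$ and any saddles $p,q$ related to $p_f$:

\textup{(i)} there is a $j$-fold from $q$ to $p$ for every $j$;

\textup{(ii)} if $p$ and $q$ lie on different orbits, then the logarithms of the moduli of the unstable multiplier of $p$ and of the stable multiplier of $q$ are incommensurable.
\end{Prop}

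\begin{proof}
The space $\D^r$ is second countable. So countably many triples $(\U,p,q)$ as in Proposition \ref{flex} account for all maps in $\N$ and all pairs of saddles related to $p_f$. Fix one triple.

Having a $j$-fold is an open condition in $\U$. It is also dense: apply Proposition \ref{flex} to an arbitrary open subset of $\U$, with $\theta$ a small positive multiple of $\xi^2$, and then choose $\sigma$ small.

Each rational relation in (ii) defines a closed subset of $\U$. This set has empty interior, since a Hamiltonian perturbation supported near $p$ changes the multipliers of $p$ and does not affect those of $q$.

Let $\mathcal R$ be the complement of all the nowhere dense sets just obtained.
\end{proof}

\subsection{Basic properties of a conjugacy near a saddle}\label{basic}
Until the end of Section \ref{sec2} we fix $f\in\mathcal R$, a $C^{1+\alpha}$ diffeomorphism $g$ and a homeomorphism $h$ satisfying \eqref{conj}. All saddles of $f$ that we consider are related to $p_f$. We call such a saddle $p$ \emph{regular} if $h(p)$ is a saddle of $g$. We write $A\asymp B$ if $A/B$ lies between two positive constants.

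Let $\ell$ be twice the period of $p$. By Theorem \ref{lin}, there are $C^{1+\beta}$ coordinates $(x_p,y_p)$ near $p$ in which
\[
f^\ell(x,y)=(\lambda_px,\mu_py),\qquad 0<\lambda_p<1<\mu_p .
\]
If $p$ is regular, let $(x'_p,y'_p)$, $\lambda'_p$, $\mu'_p$ be the corresponding objects for $g^\ell$ at $h(p)$. The coordinates on the axes extend to linearizing parameters on the global invariant manifolds. In these parameters, the restrictions of $h$ to $W^u(p)$ and $W^s(p)$ become homeomorphisms $U_p$ and $S_p$ of $\R$ with
\begin{equation}\label{self}
U_p(\mu_pt)=\mu'_pU_p(t),\qquad S_p(\lambda_pt)=\lambda'_pS_p(t).
\end{equation}
It follows that
\begin{equation}\label{expo}
|U_p(t)|\asymp|t|^{c_p},\quad |S_p(t)|\asymp|t|^{d_p},\qquad\text{where}\quad c_p=\frac{\log\mu'_p}{\log\mu_p},\quad d_p=\frac{\log\lambda'_p}{\log\lambda_p}.
\end{equation}
It also follows that $U_p(st)/U_p(t)\to1$ and $S_p(st)/S_p(t)\to1$ as $s\to1$, uniformly in $t\ne0$.

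\begin{Lm}\label{asym}
A regular saddle $p$ has a neighbourhood $Q$ such that, uniformly for $z\in Q$,
\begin{align*}
y'_p(h(z))&=(1+o(1))\,U_p(y_p(z))\quad\text{as }y_p(z)\to0,\\
x'_p(h(z))&=(1+o(1))\,S_p(x_p(z))\quad\text{as }x_p(z)\to0.
\end{align*}
\end{Lm}

\begin{proof}
Take $Q=\{|x_p|,|y_p|\le\eps\}$ so small that $h(Q)$ lies in the region where $g^\ell$ is linear. Let $z=(x,y)\in Q$. If $y=0$, then the forward $g^\ell$-orbit of $h(z)$ stays in $h(Q)$, so $y'_p(h(z))=0$.

If $y\neq0$, let $i$ be the largest integer with $\mu_p^i|y|\le\eps$. The first $i$ iterates of $z$ under $f^\ell$ lie in $Q$, and $i\to\infty$ as $y\to0$. By uniform continuity of $h$,
\[
(\mu'_p)^i\,y'_p(h(z))=y'_p\bigl(h(\lambda_p^ix,\mu_p^iy)\bigr)=U_p(\mu_p^iy)+o(1).
\]
The number $|U_p(\mu_p^iy)|$ is bounded away from zero, so the first formula follows from \eqref{self}. The second is obtained by reversing time.
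\end{proof}

From now on $C$ denotes constants that may depend on $f,g,h$ and the saddles, but not on $j$. For a sequence of $j$-boxes, $o(1)$ refers to $j\to\infty$ and is uniform on the square. We omit the index $j$ from $\Pi,\rho,m,n,T,\sigma$. Note that the $C^{1+\beta}$ norms of $f^i$ and $g^i$ are at most $e^{CT}$ for $|i|\le T$.

\begin{Lm}\label{coord}
For a sequence of $j$-boxes from $q$ to $p$, the functions $a=x_q\circ f^{-m}$ and $b=y_p\circ f^n$ are defined on $\Pi$ when $j$ is large, and
\[
a=(1+o(1))\,a_0\,(\eta-\varphi(\xi)),\qquad b=(1+o(1))\,b_0\,(\eta-\psi(\xi)).
\]
Here $a_0,b_0$ are numbers, depending on $j$, with moduli between $e^{-CT}$ and $e^{CT}$.
\end{Lm}

\begin{proof}
The functions are defined by (B2). We have $e^{-CT}\le|\nabla a|\le e^{CT}$ on $\Pi$. The oscillation of $\nabla a$ on $\Pi$ is at most $e^{CT}\rho^\beta$, which is $o(\min|\nabla a|)$ by (B1).

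By (B3), $a$ vanishes on $\operatorname{graph}\varphi$. Since $|\varphi'|<1$, we have $|\partial_\eta a|\ge|\nabla a|/\sqrt2$ on this graph. Let $a_0$ be the value of $\partial_\eta a$ at one point of the graph. Then $\partial_\eta a=(1+o(1))a_0$ on all of $\Pi$, and we integrate in $\eta$. The proof for $b$ is the same.
\end{proof}

\subsection{The second step: folds force a power law}\label{second}

\begin{Prop}\label{power}
Let $p$ and $q$ be regular saddles on different orbits. Then $c_p=d_q$, and the functions $|U_p(t)|/|t|^{c_p}$ and $|S_q(t)|/|t|^{d_q}$ are constant on each of the half-lines $t>0$ and $t<0$.
\end{Prop}

\begin{proof}
Write $U=U_p$, $S=S_q$, $c=c_p$, $d=d_q$. For each $j$ take a $j$-fold from $q$ to $p$. By (B1) and \eqref{fold}, $\sigma\to0$ and $e^{CT}=\sigma^{o(1)}$.

\medskip
\emph{Step 1. Rescaling.} On $\Pi$ put
\[
X=\frac{\eta-\varphi(\xi)}\sigma,\qquad Y=\frac{\eta-\psi(\xi)}\sigma,\qquad\text{so that}\qquad Y-X=\frac{\Delta(\xi)}\sigma\ge-\sigma .
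\]
Let $a_0,b_0$ be as in Lemma \ref{coord}, and put $s_j=S(a_0\sigma)$ and $u_j=U(b_0\sigma)$. By \eqref{expo},
\[
|s_j|=\sigma^{d+o(1)},\qquad|u_j|=\sigma^{c+o(1)}.
\]
Define the increasing homeomorphisms
\[
\hat S_j(t)=S(a_0\sigma t)/s_j,\qquad \hat U_j(t)=U(b_0\sigma t)/u_j .
\]
They satisfy $|\hat S_j(t)|\asymp|t|^d$ and $|\hat U_j(t)|\asymp|t|^c$ uniformly in $j$. By \eqref{self}, they do not change if $a_0\sigma$ is multiplied by a power of $\lambda_q$ and $b_0\sigma$ by a power of $\mu_p$. So, after passing to a subsequence, they converge locally uniformly to
\[
\bar S(t)=\frac{S(a_*t)}{S(a_*)},\qquad\bar U(t)=\frac{U(b_*t)}{U(b_*)}
\]
for some $a_*,b_*\ne0$. Put $G=\bar U\circ\bar S^{-1}$. This is an increasing homeomorphism of $\R$ with $G(0)=0$ and $|G(\tau)|\asymp|\tau|^{c/d}$.

On the topological disc $\Pi'=h(\Pi)$ consider the functions
\[
a'=x'_q\circ g^{-m},\qquad b'=y'_p\circ g^n,\qquad X'=a'/s_j,\qquad Y'=b'/u_j .
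\]
Lemmas \ref{asym} and \ref{coord} give, uniformly on $\Pi$,
\begin{equation}\label{transport}
X'\circ h=(1+o(1))\,\hat S_j(X),\qquad Y'\circ h=(1+o(1))\,\hat U_j(Y).
\end{equation}

\medskip
\emph{Step 2. The image of the fold.} We claim the following.
\begin{itemize}
\item[(P1)] Let $w_j\in\Pi'$. If $X'(w_j)\to\tau$, then $\liminf Y'(w_j)\ge G(\tau)$. If $Y'(w_j)\to\tau$, then $\limsup X'(w_j)\le G^{-1}(\tau)$.
\item[(P2)] For each $\tau\in\R$ there are $w_j\in\Pi'$ with $X'(w_j)\to\tau$ and $Y'(w_j)\to G(\tau)$.
\item[(P3)] On $\partial\Pi'$ we have $|a'|+|b'|\ge\sigma^{o(1)}$.
\end{itemize}
Property (P1) follows from \eqref{transport}, the inequality $Y\ge X-\sigma$ and the monotonicity of $\hat S_j$ and $\hat U_j$.

For (P2), let $\xi_j$ be a minimum point of $\Delta$, let $t=\bar S^{-1}(\tau)$, and put $z_j=(\xi_j,\varphi(\xi_j)+\sigma t)$. Since $\sigma/\rho\to0$, this point lies in $\Pi$ for large $j$. By \eqref{fold}, $X(z_j)=t$ and $|Y(z_j)-t|<\sigma$. Take $w_j=h(z_j)$.

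For (P3), note that $|\eta-\varphi|+|\eta-\psi|>\sigma^{1/j}$ on all four sides of $\Pi$, by \eqref{fold} and the bounds $|\varphi|,|\psi|<\rho/2$. Now apply Lemmas \ref{coord} and \ref{asym} and \eqref{expo}.

\medskip
\emph{Step 3. The function $G$ is concave.} Suppose first that $c\le d$. Fix $\tau_0\in\R$ and $L>|\tau_0|+1$, and take points $w_j$ given by (P2) for $\tau_0$. Put $\tau_j=X'(w_j)$. In the chart at $h(q)$, the point $g^{-m}(w_j)$ has coordinates $(s_j\tau_j,y_j)$ for some $y_j\to0$. Consider the curve
\[
\Gamma_j(\tau)=g^m(s_j\tau,y_j),\qquad|\tau|\le L .
\]
It passes through $w_j$, and $X'(\Gamma_j(\tau))=\tau$.

The curve $g^n\circ\Gamma_j$ has length at most $e^{CT}|s_j|=\sigma^{d+o(1)}$. Hence it stays in the chart at $h(p)$, and $|a'|+|b'|\le\sigma^{c+o(1)}$ along $\Gamma_j$. By (P3), $\Gamma_j$ does not meet $\partial\Pi'$. Therefore it lies in $\Pi'$.

Let
\[
\Phi_j(\tau)=Y'(\Gamma_j(\tau))=u_j^{-1}\,y'_p\bigl(g^T(s_j\tau,y_j)\bigr).
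\]
The oscillation of $\Phi'_j$ on $[-L,L]$ is at most
\[
e^{CT}\,\frac{|s_j|^{1+\beta}}{|u_j|}=\sigma^{(1+\beta)d-c+o(1)},
\]
which tends to zero. Thus $\Phi_j(\tau)=G(\tau_0)+k_j(\tau-\tau_j)+o(1)$ uniformly on $[-L,L]$, for some numbers $k_j$. By (P1), $\liminf\Phi_j(\tau)\ge G(\tau)$ for every $\tau\in[-L,L]$. Taking $\tau=\tau_0\pm1$, we see that the $k_j$ are bounded. If $k_*$ is one of their limit points, then
\[
G(\tau)\le G(\tau_0)+k_*(\tau-\tau_0)\qquad\text{for }|\tau|\le L .
\]
Since $\tau_0$ and $L$ were arbitrary, $G$ is concave.

If $c>d$, we exchange the roles of the two saddles. Let $(x_j,y_j)$ now be the coordinates of $g^n(w_j)$ in the chart at $h(p)$, and put $\Gamma_j(\tau)=g^{-n}(x_j,u_j\tau)$ and $\Phi_j=X'\circ\Gamma_j$. As before, $\Gamma_j$ lies in $\Pi'$, and the oscillation of $\Phi_j'$ is at most $\sigma^{(1+\beta)c-d+o(1)}\to0$. The second half of (P1) shows that $G^{-1}$ has a supporting line from below at each point. So $G^{-1}$ is convex, and $G$ is again concave.

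\medskip
\emph{Step 4. Conclusion.} Since $G$ is concave and $G(0)=0$, the ratio $G(\tau)/\tau$ is non-increasing on $\R\setminus\{0\}$. In particular, on $(0,\infty)$ it is bounded by its value at $\tau=-1$. But it is comparable to $|\tau|^{c/d-1}$. Hence $c=d$.

Fix a sign and write
\[
|\bar U(\pm e^v)|=e^{cv+P_1(v)},\qquad|\bar S(\pm e^v)|=e^{cv+P_2(v)} .
\]
By \eqref{self}, the continuous functions $P_1$ and $P_2$ have periods $\log\mu_p$ and $|\log\lambda_q|$ respectively. Their difference is monotone, because $\bar U/\bar S=G(\bar S)/\bar S$.

Choose integers $n_i\to\infty$ such that $n_i\log\mu_p\to0$ modulo $|\log\lambda_q|$. Then $(P_1-P_2)(v+n_i\log\mu_p)\to(P_1-P_2)(v)$ for every $v$, so the monotone function $P_1-P_2$ is constant. Therefore $P_1$ and $P_2$ have both periods. These periods are incommensurable by Proposition \ref{gen}(ii), so $P_1$ and $P_2$ are constant.
\end{proof}

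\subsection{The third step: the power is equal to one}\label{third}

\begin{Lm}\label{transfer}
Let $p$ and $q$ be regular saddles on different orbits. Let $z$ be a transverse intersection of $W^u(p)$ and $W^s(q)$, with parameter $t_0$ on $W^u(p)$. Suppose that $U_p$ is differentiable at $t_0$. Then:

\textup{(a)} the ratio $U_q(t)/t$ has a finite limit as $t\to0$;

\textup{(b)} this limit is nonzero if $U_p'(t_0)\neq0$ and $h(z)$ is a transverse intersection of $W^u(h(p))$ and $W^s(h(q))$;

\textup{(c)} if the limit is nonzero, then $U_q$ is linear.

The same statements hold with stable and unstable objects exchanged.
\end{Lm}

\begin{proof}
Apply an iterate of $f$ that fixes $p$ and $q$. By \eqref{self}, we may then assume that $z$ lies in the local stable manifold of $q$, in the interior of the neighbourhood given by Lemma \ref{asym}. Let $z(t)$ be the point of $W^u(p)$ with parameter $t$. As $t\to t_0$,
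\[
y_q(z(t))=(k+o(1))(t-t_0),\qquad y'_q(h(z(t)))=(k'+o(1))(t-t_0).
\]
Here $k\ne0$ by transversality, and $k'\neq0$ under the assumptions of (b). By Lemma \ref{asym}, $U_q(y)/y\to k'/k$ as $y\to0$. This proves (a) and (b).

By \eqref{self}, for $t\neq0$ and $i\to\infty$,
\[
U_q(t)=(\mu'_q)^iU_q(\mu_q^{-i}t)=(\mu'_q/\mu_q)^i\,(k'/k+o(1))\,t .
\]
If $k'\ne0$, this forces $\mu'_q=\mu_q$ and $U_q(t)=(k'/k)\,t$.
\end{proof}

\begin{Prop}\label{horse}
There is a periodic orbit of $f$, related to $p_f$, each of whose points $o$ is regular and has linear $U_o$ and $S_o$.
\end{Prop}

\begin{proof}
The orbit of $p_f$ has a transverse homoclinic point. So $f$ has a horseshoe $\Lambda$ of positive entropy whose periodic points are related to $p_f$. The set $h(\Lambda)$ is locally maximal for $g$ and carries an ergodic measure of positive entropy. By Theorem \ref{katok}, applied to an isolating neighbourhood of $h(\Lambda)$, the map $g$ has a horseshoe $\Lambda'\subset h(\Lambda)$. All periodic points in $h^{-1}(\Lambda')$ are regular.

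Let $o$ be one of these points. There are a periodic point $p\in h^{-1}(\Lambda')$ on another orbit and a point
\[
z'\in\Lambda'\cap W^u(h(p))\cap W^s(h(o)).
\]
This intersection is transverse for $g$, because $z'\in\Lambda'$. The intersection at $z=h^{-1}(z')$ is transverse for $f$, because $z\in\Lambda$.

By Proposition \ref{power}, $U_p$ is a power function on each half-line. So it has a nonzero derivative at the parameter of $z$. Lemma \ref{transfer} now shows that $U_o$ is linear. Exchanging stable and unstable objects, we find that $S_o$ is linear.
\end{proof}

\subsection{The fourth step: a proof of Theorem \ref{rigid}}\label{fourth}
Let $q$ be any saddle related to $p_f$ that does not lie on the orbit given by Proposition \ref{horse}. We first show that $q$ is regular.

Choose $o$ on that orbit such that $W^u(o)$ meets $W^s(q)$ transversally. Let $\ell$ be twice the period of $q$. Suppose that the spectral radius of $Dg^\ell(h(q))$ is less than $\mu_q$. Then for a suitable metric, and for a small square $Q=\{|x_q|,|y_q|\le\eps\}$, we have $\|Dg^\ell\|\le\nu<\mu_q$ on $h(Q)$.

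Take a transverse intersection $z$ of $W^u(o)$ with $\{y_q=0\}$ in the interior of $Q$. For large $i$, let $I_i$ be the arc of $W^u(o)$ that starts at $z$ and along which $y_q$ increases from $0$ to $\eps\mu_q^{-i}$. Its length is $O(\mu_q^{-i})$. The same is true of $h(I_i)$, because $U_o$ is linear. The first $i$ iterates of $I_i$ under $f^\ell$ lie in $Q$. Hence $g^{\ell i}(h(I_i))$ has length $O(\nu^i\mu_q^{-i})$, which tends to zero. However, the endpoints of this arc converge to the distinct points $h(q)$ and $h(0,\eps)$. This is a contradiction.

So $Dg^\ell(h(q))$ has an eigenvalue of modulus at least $\mu_q>1$. Reversing time, we see that it also has an eigenvalue of modulus at most $\lambda_q<1$. Thus $q$ is regular.

Proposition \ref{power} now gives $c_q=d_o=1$, so $|U_q(t)|\asymp|t|$. By Lemma \ref{transfer}(a), the ratio $U_q(t)/t$ has a limit at $0$, and this limit cannot vanish. By Lemma \ref{transfer}(c), $U_q$ is linear. In the same way $S_q$ is linear.

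Together with Proposition \ref{horse}, this proves part (b) of Theorem \ref{rigid} for all saddles related to $p_f$. The restrictions of $h$ to $W^u(q)$ and $W^s(q)$ are therefore $C^1$ diffeomorphisms that conjugate the return maps, and part (a) follows. \qed

\section{A proof of Theorems \ref{main} and \ref{smooth}}\label{sec3}

A flat tangency can be unfolded, by a perturbation that is small in $C^k$, into a wave of height $\sigma$ with about $\sigma^{-1/k}$ oscillations. Functions from a compact subset of $C^k$ have fewer oscillations of that height. Theorem \ref{rigid} guarantees that a conjugacy cannot make the wave substantially lower.

\subsection{Oscillations in a compact family}
For $\F\subset C^0[-1,1]$ and $\tau>0$, let $N(\F,\tau)$ be the supremum of the integers $N\ge0$ with the following property: some $\Psi\in\F$ takes values of alternating signs and of modulus at least $\tau$ at $N$ increasing points. For empty $\F$ we put $N(\F,\tau)=0$.

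\begin{Lm}\label{osc}
Let $k\ge1$ and let $\F$ be compact in $C^k[-1,1]$. Then $N(\F,\tau)$ is finite, and $N(\F,\tau)=o(\tau^{-1/k})$ as $\tau\to0$.
\end{Lm}

\begin{proof}
The derivatives $\Psi^{(k)}$, $\Psi\in\F$, have a common bounded modulus of continuity $\omega$. Suppose that $\Psi$ alternates at $N\ge2(k+2)$ points. Then some $k+2$ consecutive points lie in an interval $J$ of length at most $l=4(k+2)/N$. The function $\Psi$ has $k+1$ zeros in $J$. By Rolle's theorem, each of $\Psi,\Psi',\dots,\Psi^{(k)}$ vanishes somewhere in $J$. Hence $\tau\le\max_J|\Psi|\le l^k\omega(l)$, that is,
\[
\tau N^k\le(4k+8)^k\,\omega\bigl((4k+8)/N\bigr).
\]
Both assertions follow.
\end{proof}

\subsection{Compact families attached to $\K$}
Let $p'$ be a saddle of $g\in\Diff^r(M)$. A \emph{gauge} at $p'$ is a pair $(\gamma,w)$ of the following kind:
\begin{itemize}
\item $\gamma:[-1,1]\to W^u(p')$ is a $C^r$ embedding with $\gamma(0)=p'$;
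\item $w:M\to\R$ is a $C^r$ function that vanishes on a local stable manifold of $p'$ and has $dw(p')\neq0$.
\end{itemize}
Local invariant manifolds are of class $C^r$ and depend continuously on $g$ in the $C^r$ topology. So every pair $(g,p')$ has a neighbourhood on which a gauge can be chosen continuously. Countably many such neighbourhoods cover all pairs.

The intersection of $\K$ with an open set is again a countable union of compact sets. We therefore obtain compact sets $\mathcal Z_1\subset\mathcal Z_2\subset\cdots$ of triples $(g,\gamma,w)$ with the following property: for every $g\in\K$ and every saddle $p'$ of $g$, there is a gauge $(\gamma,w)$ at $p'$ such that $(g,\gamma,w)\in\mathcal Z_j$ for all large $j$. The sets
\[
\F_{j,T}=\{\,w\circ g^T\circ\gamma:\ (g,\gamma,w)\in\mathcal Z_j\,\}
\]
are compact in $C^r[-1,1]$. They depend on $\K$, but not on $f$.

\subsection{Completion of the proof of Theorem \ref{main}}
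Let $\mathcal O_j$ be the set of $f\in\N$ that have a $j$-box from $p_f$ to $p_f$, a number $\sigma>0$ and points $\xi_1<\dots<\xi_N$ such that the values $\Delta(\xi_i)$ have alternating signs,
\begin{equation}\label{wave}
|\Delta(\xi_i)|>\sigma\quad\text{for all }i,\qquad\text{and}\qquad N>N\bigl(\F_{j,T},\,e^{-jT}\sigma\bigr).
\end{equation}
The set $\mathcal O_j$ is open, because boxes persist.

It is also dense. Given a nonempty open set $\U\subset\N$, take $k,\eps,\Pi,m,n$ from Proposition \ref{flex} with $p=q=p_f$. For small $\sigma$ put
\[
\theta(\xi)=2\sigma\cos\nu\xi,\qquad\nu=\Bigl(\frac{\eps}{4\sigma}\Bigr)^{1/k}.
\]
All derivatives of $\theta$ of order at most $k$ are bounded by $\eps/2$, so $\theta$ is the gap of a box of some $f\in\U$. This gap takes the values $\pm2\sigma$ alternately at $N\ge2\rho\nu/\pi-1$ points. The numbers $j,T,\rho,\eps$ do not depend on $\sigma$. Hence $N$ is at least a positive constant times $\sigma^{-1/k}$, while $N(\F_{j,T},e^{-jT}\sigma)=o(\sigma^{-1/k})$ by Lemma \ref{osc}. So \eqref{wave} holds when $\sigma$ is small.

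Now let $f$ belong to the residual set $\mathcal R\cap\bigcap_j\mathcal O_j$, and suppose that \eqref{conj} holds for some $g\in\K$. Put $p=p_f$. Since $r\ge2$, Theorem \ref{rigid} applies: $h(p)$ is a saddle of $g$ and $U_p$ is linear. Choose a gauge $(\gamma,w)$ at $h(p)$ such that $(g,\gamma,w)\in\mathcal Z_j$ for all large $j$.

For each $j$ take a box satisfying \eqref{wave}, and let $z_i=(\xi_i,\varphi(\xi_i))$. By Lemmas \ref{asym} and \ref{coord} and the linearity of $U_p$,
\[
y'_p\bigl(g^n(h(z_i))\bigr)=(1+o(1))\,U_p(1)\,b_0\,\Delta(\xi_i).
\]
Near $h(p)$, the function $w$ is the product of $y'_p$ and a continuous function that does not vanish. The points $g^n(h(z_i))$ are close to $h(p)$ by (B2). Hence, for large $j$, the numbers $w(g^n(h(z_i)))$ have alternating signs, and their moduli are at least $e^{-CT}\sigma>e^{-jT}\sigma$.

On the other hand, the points $g^{-m}(h(z_i))=h(f^{-m}(z_i))$ lie in monotone order on the arc $h(W^u_{1/j}(p))$. For large $j$ this arc is contained in $\gamma([-1,1])$. So the function $w\circ g^T\circ\gamma\in\F_{j,T}$ takes values of alternating signs and of modulus at least $e^{-jT}\sigma$ at $N$ increasing points. This contradicts \eqref{wave}. \qed

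\subsection{A proof of Theorem \ref{smooth} and of the corollaries}
Measure norms in a finite real analytic atlas. For $r<\infty$, consider the sets
\[
\bigl\{g:\ \|g^{\pm1}\|_{C^{r+1/i}}\le i\bigr\},\qquad i\ge2 .
\]
For $r=\infty$, consider the sets
\[
\bigl\{g:\ \|g^{\pm1}\|_{C^k}\le i^{k+1}(k!)^i\ \text{ for all }k\bigr\},\qquad i\ge1 .
\]
By the Arzel\`a--Ascoli theorem, each of these sets has compact closure in $\Diff^r(M)$. In the first case their union contains all $C^s$ diffeomorphisms with $s>r$. In the second it contains all analytic and Gevrey diffeomorphisms. So Theorem \ref{smooth} follows from Theorem \ref{main}. Homeomorphic closed analytic surfaces are analytically diffeomorphic, so nothing is gained by looking for a model on another surface.

The image of a continuous finite-parameter family is a countable union of compact sets. This gives Corollary \ref{fam}.

Finally, let $\mathcal T\subset\D^r$ be an open set in which maps with a homoclinic tangency are dense. By \cite{N1,Du}, countably many Newhouse domains cover an open dense subset of $\mathcal T$. The maps with a model in $\K$ form a meager subset of each of these domains, and hence of $\mathcal T$. Area-preserving maps with an elliptic periodic point (a periodic point with non-real multipliers) form an open set, and maps with a homoclinic tangency are dense in it \cite{GT}. This gives Corollary \ref{ell}. \qed

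\section{Limits of the method and open problems}\label{sec4}

The proof uses dimension two in two places. Theorem \ref{katok} provides saddles of the model, about which nothing is assumed. Also, the distance to an invariant manifold is measured by a single coordinate. In higher dimensions a model may have a neutral direction along a whole horseshoe.

\medskip
\noindent\textbf{Problem 1.} \emph{Does Theorem \ref{smooth} hold in some open set of diffeomorphisms of every closed manifold of dimension at least three?}
\medskip

The obstruction of \cite{DN} depends only on the dynamics on the non-wandering set. Ours uses the conjugacy on the ambient surface.

\medskip
\noindent\textbf{Problem 2.} \emph{Can a generic $C^r$ map in a Newhouse domain be conjugate to a $C^{r+1}$ surface diffeomorphism when both are restricted to their non-wandering sets?}
\medskip

The folds of Section \ref{first} are produced by a category argument, which gives no information about measure.

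\medskip
\noindent\textbf{Problem 3.} \emph{In a generic finite-parameter family of maps in a Newhouse domain, does the conclusion of Theorem \ref{rigid} hold for almost every parameter?}

\end{document}
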